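\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\def\co{\colon\thinspace}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\s}{\mathfrak s}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Band maps, homological actions and Floer simple knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the null-homologous knots with simple knot Floer homology in every closed oriented $3$--manifold: each is a Borromean knot, possibly the unknot, in a connected summand. Ni obtained this classification in $\#^n(S^1\times S^2)$. We also prove Sivek's conjecture that the next-to-top term of knot Floer homology has rank at least that of the top term. Both results come from factoring Ni's homological action on sutured Floer homology through a pair of band maps.
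\end{abstract}

\section{Introduction}

Heegaard Floer homology \cite{OSzAnn1} assigns a group $\HF(Y)$ to a closed, connected, oriented $3$--manifold $Y$. A null-homologous knot $K\subset Y$ has a knot Floer homology group $\HFK(Y,K)$ \cite{OSzKnot,Ras}, and a spectral sequence gives
$$\rank\HFK(Y,K)\ge\rank\HF(Y).$$
The knot is called {\it Floer simple} if the two ranks agree. All ranks in this paper are taken with coefficients in $\F=\Z/2\Z$, or in a field containing it.

Let $Y_n=\#^n(S^1\times S^2)$. The {\it Borromean knot} $B_g\subset Y_{2g}$ is the binding of the open book whose page has genus $g$ and connected boundary, and whose monodromy is the identity. Thus $B_0$ is the unknot in $S^3$. These knots are Floer simple \cite{OSzKnot}. In \cite{NiAct}, Ni defined an action of $H_1(M,\partial M)$ on the sutured Floer homology of $(M,\gamma)$, and proved that it is compatible with surface decompositions. He deduced that the Borromean knots account for all null-homologous Floer simple knots in $Y_n$ \cite[Theorem~1.3]{NiAct}. Our main theorem removes the hypothesis on the ambient manifold.

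\begin{thm}\label{thm:Main}
Let $K$ be a null-homologous knot in a closed, connected, oriented $3$--manifold $Y$. Then $K$ is Floer simple if and only if
$$(Y,K)\cong(Y_{2g},B_g)\#Z$$
for some $g\ge0$ and some closed $3$--manifold $Z$, the sum being taken away from the knot.
\end{thm}

In particular, the unknot is the only null-homologous Floer simple knot in a rational homology sphere, or in an irreducible manifold.

Several cases were known. For $Y=S^3$ the theorem follows from Ozsv\'ath and Szab\'o's genus detection \cite{OSzGenus}. Eftekhary \cite{Ef} announced it for integer homology spheres; we do not use that work. Baldwin and Vela-Vick \cite{BVV} proved it for fibered knots. In irreducible manifolds with nonzero Thurston norm, it was proved for null-homotopic knots by Ni \cite{NiInt}, and recently for all rationally null-homologous knots by Chen \cite{Chen}. See also Li, Xie and Zhang \cite{LXZ} for knots in sutured manifolds. Our proof uses the theorems of Baldwin--Vela-Vick and of Chen. The latter, which comes from a preprint, enters only in Lemma~\ref{lem:Torsion}, and is not needed when the Thurston norm of $Y$ vanishes.

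An oriented null-homologous link $L\subset Y$ with $n$ components is {\it Floer simple} if its knotification $\kappa(L)\subset Y\#Y_{n-1}$ \cite{OSzKnot} is. The next result extends \cite[Proposition~1.4]{NiAct} from $S^3$ to all manifolds.

\begin{cor}\label{cor:Link}
An oriented null-homologous link $L\subset Y$ is Floer simple if and only if $(Y,L)$ is a connected sum, taken away from the links, of a closed manifold and of bindings of open books with identity monodromy.
\end{cor}

\subsection{The next-to-top term}

The first step towards Theorem~\ref{thm:Main} is a study of the differentials that enter and leave the extreme Alexander grading. It also settles the following inequality.

\begin{thm}\label{thm:Sivek}
Let $K\subset Y$ be a null-homologous knot, and let $F$ be a Seifert surface of genus $g\ge1$. Then
$$\rank\HFK(Y,K,[F],g-1)\ge\rank\HFK(Y,K,[F],g).$$
This holds in each Spin$^c$ structure $\s$ on $Y$. If $\s$ is torsion, then for each Maslov grading $d$,
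$$\rank\HFK_{d-1}(Y,K,\s,[F],g-1)\ge\rank\HFK_{d}(Y,K,\s,[F],g).$$
\end{thm}

For knots in $S^3$, Baldwin and Vela-Vick asked whether the next-to-top term is always nonzero, and Sivek asked for the inequality above \cite{BVV}. The general statement is \cite[Conjecture~1.2]{BW}. It was known for fibered knots \cite{BVV}, and for knots in generalized L-spaces with $b_1\le1$ whose top term lies in one $\Z/2\Z$--grading \cite{NiNext}. Further families were treated by Binns and Wan \cite{BW} and by Zhu \cite{Zhu}. Equality holds for the $(2,2n+1)$--cable of any knot in $S^3$ when $n$ is large \cite{HedCable}.

When $b_1(Y)$ is small, we get a quantitative form of Theorem~\ref{thm:Main}. It is sharp for the trefoil.

\begin{thm}\label{thm:Gap}
With $K$ and $F$ as in Theorem~\ref{thm:Sivek}, suppose that $H_1(F;\Q)\to H_1(Y;\Q)$ is not injective, as is the case if $b_1(Y)<2g$. Then
$$\rank\HFK(Y,K)\ge\rank\HF(Y)+2\rank\HFK(Y,K,[F],g).$$
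\end{thm}

\begin{rem}
We do not classify Floer simple knots whose homology class is nonzero. In lens spaces, that problem is closely tied to the Berge conjecture.
\end{rem}

The proofs rest on one construction. Cutting $F$ along an arc changes $K$ by a band move. Going down this band and back multiplies by $U$ or $V$, a fact which Juh\'asz, Miller and Zemke \cite{JMZ} used to bound torsion orders. For a suitable pair of band maps, the composition in the other order is the homological action of the core of the band. Ni's decomposition theorem controls this action in the extreme grading.

Section~2 collects background. In Section~3 we construct the band maps and prove Theorems~\ref{thm:Sivek} and \ref{thm:Gap}. Section~4 shows that a homological action of maximal rank constrains the support of sutured Floer homology. Section~5 contains a fibering criterion for planar surfaces. Theorem~\ref{thm:Main} is proved in Section~6, and Corollary~\ref{cor:Link} in Section~7.

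\section{Link Floer homology and the homological action}

We assume familiarity with link Floer homology \cite{OSzLink} and sutured Floer homology \cite{Ju1,Ju2}. Seifert surfaces are connected. The {\it support} of a Floer group is the set of Spin$^c$ structures in which it is nonzero.

\subsection{The link Floer complex}

Let $(\Sigma,\bs\alpha,\bs\beta,\mathbf w,\mathbf z)$ be an admissible diagram for an oriented null-homologous link $L\subset Y$, and let $\omega$ be a $1$--cycle on $\Sigma$. For a Whitney disk $\phi$, write $\partial_\alpha\phi$ for the part of its boundary on the $\alpha$--curves. Put
$$\Lambda=\F(t),\qquad R=\Lambda[U,V]/(U^2,V^2).$$
Let $C(L;\omega)$ be the free $R$--module on $\mathbb T_\alpha\cap\mathbb T_\beta$, with
$$\partial\mathbf x=\sum_{\mathbf y}\sum_{\{\phi\in\pi_2(\mathbf x,\mathbf y)\,|\,\mu(\phi)=1\}}\#\widehat{\mathcal M}(\phi)\;t^{\omega\cdot\partial_\alpha\phi}\,U^{n_{\mathbf w}(\phi)}V^{n_{\mathbf z}(\phi)}\,\mathbf y.$$
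Holomorphic polygons are weighted in the same way. The weight is additive and involves only the $\alpha$--curves, so the usual invariance and associativity arguments apply. Unless we say otherwise, each component of $L$ has one pair of basepoints.

A Seifert surface $F$ gives an Alexander grading, in which $U$ has degree $-1$ and $V$ has degree $1$. Let $H(L;\omega)=\bigoplus_iH(L,i;\omega)$ be the homology of $C(L;\omega)/(U,V)$. After cancellation, we may replace $C(L;\omega)$ by $H(L;\omega)\otimes_\Lambda R$, with differential
$$\partial=U\partial_w+V\partial_z+UV\partial_{wz}.$$
Here $\partial_w$ raises the Alexander grading by one, $\partial_z$ lowers it by one, and $\partial_w\partial_z=\partial_z\partial_w$. For a knot, $H(K;0)=\HFK(Y,K)\otimes\Lambda$, and $\partial_z,\partial_w$ are the first differentials in the two spectral sequences converging to $\HF(Y)\otimes\Lambda$. Both vanish if $K$ is Floer simple.

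We use the following standard facts.
\begin{itemize}
\item[(F1)] If $[\omega]\in H_1(Y)$ is torsion, then $C(L;\omega)\cong C(L;0)$. Indeed, $\omega\cdot\partial_\alpha\phi$ then depends only on the ends of $\phi$, and we can rescale the generators.
\item[(F2)] $\rank H(L,i;\omega)\le\rank H(L,i;0)$ in each Spin$^c$ structure, and in each Maslov grading if the Spin$^c$ structure is torsion. This is because setting $t=1$ cannot increase the rank of a matrix over $\F[t^{\pm1}]$.
\item[(F3)] Adding a pair of basepoints tensors $C(L;\omega)$ with a two-dimensional space having generators in Alexander gradings $\pm\frac12$ \cite{OSzLink,ZQuasi}.
\item[(F4)] If $L$ has $n$ components, then $H(L,i;\omega)=0$ for $|i|>\frac12(n-\chi(F))$. This follows from the adjunction inequality \cite{OSzKnot,Ju3} and (F2).
\item[(F5)] Conjugation gives $\HFK_d(Y,K,\s,i)\cong\HFK_{d-2i}(Y,K,\overline\s,-i)$, and interchanges $\partial_w$ and $\partial_z$ \cite{OSzKnot}.
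\end{itemize}

\subsection{Sutured manifold decomposition}

Let $(M,\gamma)$ be a balanced sutured manifold, and let $\omega,\xi$ be relative $1$--cycles on a Heegaard surface. We define $SFH(M;\omega)$ over $\Lambda$ using the weight $t^{\omega\cdot\partial_\alpha\phi}$. As in (F1), its isomorphism type depends only on $[\omega]\in H_1(M,\partial M)/\mathrm{Tors}$. Ni's action $A_\xi$ counts the same disks as the differential, with the additional factor $\xi\cdot\partial_\alpha\phi$. On homology it depends only on $[\xi]\in H_1(M,\partial M)/\mathrm{Tors}$ \cite[Lemma~2.4]{NiAct}. The group $H(L;\omega)$ is the sutured Floer homology of the exterior of $L$ with two meridional sutures on each boundary torus, so $H_1(Y,L)$ acts on it.

\begin{lem}\label{lem:Deriv}
$A_\omega=0$ on $SFH(M;\omega)$.
\end{lem}
\begin{proof}
Let the derivation $D=t\frac d{dt}$ act on the coefficients of chains. Then $A_\omega=D\partial-\partial D$, so $A_\omega$ takes cycles to boundaries.
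\end{proof}

All the sutured manifolds that we decompose are strongly balanced: $\chi(R_+)=\chi(R_-)$ on each boundary component.

\begin{thm}[Juh\'asz, Ni]\label{thm:Decomp}
Let $(M,\gamma)\stackrel{S}{\rightsquigarrow}(M',\gamma')$ be one of the following decompositions.
\begin{itemize}
\item[\rm(a)] $M$ is the exterior of an $n$--component link, and $S$ is a Seifert surface.
\item[\rm(b)] $S$ is a product annulus whose boundary curves are nonzero in $H_1(R(\gamma))$.
\end{itemize}
Let $i_*\co H_1(M,\partial M)\to H_1(M',\partial M')$ be the natural map. Then $SFH(M';i_*\omega)$ is isomorphic to the part of $SFH(M;\omega)$ in Alexander grading $-\frac12(n-\chi(S))$ in case {\rm(a)}, and to all of $SFH(M;\omega)$ in case {\rm(b)}. The isomorphism takes $A_{i_*\xi}$ to $A_\xi$. It covers a map of Spin$^c$ structures which is affine over $H_1(M')\to H_1(M)$, and which preserves the values of $c_1$ on $H_2(M')$.
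\end{thm}
\begin{proof}
For $\omega=0$, Juh\'asz identifies $SFH(M')$ with the summand of $SFH(M)$ in the outer Spin$^c$ structures \cite[Theorem~1.3]{Ju2}. The map on Spin$^c$ structures extends vector fields from $M'$ to $M$ \cite[Section~5]{Ju3}. In case (a) the outer summand is the one stated. In case (b), the adjunction inequality of \cite[Section~4]{Ju3}, applied to both orientations of $S$, shows that the whole support is outer.

Compatibility with the action is \cite[Theorem~1.1]{NiAct}. Its proof uses only Juh\'asz's surface diagram, and gives more. Every class in $H_1(M,\partial M)$ has a representative $\omega$, with a lift $\omega'$ representing $i_*[\omega]$, such that
$$\omega\cdot\partial_\alpha\phi=\omega'\cdot\partial_\alpha\phi'$$
whenever $\phi$ and $\phi'$ are corresponding holomorphic disks in the two complexes. Applying this to both $\omega$ and $\xi$ gives the twisted statement.
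\end{proof}

\subsection{The Thurston norm}

Let $X$ be an irreducible manifold bounded by incompressible tori, with two sutures of slope $h_j$ on the $j$th torus. Write $x$ for the Thurston seminorm on $H^1(X)\cong H_2(X,\partial X)$. The support of $SFH(X)$ lies in an affine space over $H_1(X)$, and is centrally symmetric. Its width is given by
\begin{equation}\label{eq:Width}
\max_{\s,\s'\text{ in the support}}\psi(\s-\s')=x(\psi)+\sum_j|\psi(h_j)|,\qquad\psi\in H^1(X).
\end{equation}
See \cite{OSzNorm} for links in $S^3$, and \cite[Section~7]{FJR} in general.

\section{Band maps}

In this section $K\subset Y$ is a knot with a Seifert surface $F$ of genus $g\ge1$, and $a\subset F$ is a nonseparating proper arc. Removing a neighborhood of $a$ gives a surface $F_a$, bounded by a two-component link $L$. Let $\xi$ be a short arc across the removed strip, with its ends on $L$. Let $\widetilde K$ denote $K$ with two pairs of basepoints. We take Alexander gradings with respect to $F$ and $F_a$.

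\subsection{Three compositions}

\begin{prop}\label{prop:Band}
For any $1$--cycle $\omega$, there are $R$--linear chain maps
$$s^\pm\co C(\widetilde K;\omega)\to C(L;\omega),\qquad m^\pm\co C(L;\omega)\to C(\widetilde K;\omega)$$
of Alexander degree $\pm\frac12$, such that
$$m^-s^-\simeq U\cdot\mathrm{id},\qquad m^+s^+\simeq V\cdot\mathrm{id},$$
and $s^+m^-$ induces $A_\xi$ on $H(L;\omega)$.
\end{prop}

These are Zemke's band maps \cite{ZFun}, and the first two relations are known; see \cite{JMZ}. We derive all three together.

\begin{proof}
Take a ball $B$ around $a$, which meets each of $K$ and $L$ in two trivial arcs, and outside of which they agree. Add $n$ one-handles to $B$, away from the links, so that the complement becomes a handlebody containing the rest of the links as two trivial arcs. We get a diagram
$$(\Sigma,\bs\alpha,\bs\beta,\bs\delta,\{w_1,w_2\},\{z_1,z_2\}),$$
where $(\bs\alpha,\bs\beta)$ represents $\widetilde K$ and $(\bs\alpha,\bs\delta)$ represents $L$. The curves $\beta_1,\dots,\beta_n$ are the belt circles of the handles, and $\delta_1,\dots,\delta_n$ are small translates of them. The remaining curves $\beta_0,\delta_0$ cut $\partial B$ into four bigons, containing $w_1,z_1,w_2,z_2$ in cyclic order. We put the feet of the handles near $w_1$. Let $\bs\beta',\bs\beta'',\bs\delta'$ be further small translates, and wind $\bs\alpha$ to achieve admissibility.

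Any two of the five systems $\bs\beta,\bs\delta,\bs\beta',\bs\delta',\bs\beta''$ form a diagram with $2^{n+1}$ generators, representing an unknot or an unlink in $Y_n$. Its complex over $\F[U,V]$ has free homology of rank $2^{n+1}$, so the differential is zero. Consider the two Maslov gradings $(\gr_{\mathbf w},\gr_{\mathbf z})$, normalized so that each has maximum $0$ on the generators. Then $U$ has bidegree $(-2,0)$ and $V$ has bidegree $(0,-2)$.

For two systems of the same letter, $\gr_{\mathbf w}=\gr_{\mathbf z}$ on generators, and one generator $\Theta$ has bidegree $(0,0)$. For two systems of different letters, there are unique generators $\theta^+$ of bidegree $(0,-1)$ and $\theta^-$ of bidegree $(-1,0)$. They differ only in the coordinate on the curves numbered $0$.

Define
$$C_{\alpha\beta}\xrightarrow{\,s^-\,}C_{\alpha\delta}\xrightarrow{\,m^-\,}C_{\alpha\beta'}\xrightarrow{\,s^+\,}C_{\alpha\delta'}\xrightarrow{\,m^+\,}C_{\alpha\beta''}$$
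by counting triangles with a vertex at $\theta^-,\theta^-,\theta^+,\theta^+$ respectively. We identify complexes with the same letters by the triangle maps for $\Theta$, which are the usual homotopy equivalences. Since $F$ is the union of $F_a$ and the band, Zemke's grading formula \cite[Section~7]{ZGr} shows that the triangles with a vertex at $\theta^\pm$ shift the Alexander grading by $\pm\frac12$. By associativity, it remains to compute three products of the $\theta$'s.

If we forget $\mathbf z$, the five systems are related by isotopies and handleslides. The product of the top generators is then the top generator \cite{OSzAnn1}. The same is true if we forget $\mathbf w$. Hence products preserve the bidegree. The only element of bidegree $(0,-2)$ is $V\Theta$, and forgetting $\mathbf z$ shows that $\theta^+\cdot\theta^+\ne0$. So $\theta^+\cdot\theta^+=V\Theta$, and likewise $\theta^-\cdot\theta^-=U\Theta$. This proves the first two relations.

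For the third, we count triangles for $(\bs\delta,\bs\beta',\bs\delta')$ which avoid all the basepoints. Their domains lie in the thin regions between translates. For $i\ge1$ there is the usual small triangle joining the top points. The curves $\delta_0,\delta_0'$ cobound two thin bigons, and we may assume that $\beta'_0$ crosses each of them once. Reversing the order of two curves exchanges the roles of their two intersection points. So the coordinates of $\theta^-_{\delta\beta'}$ and $\theta^+_{\beta'\delta'}$ on $\beta_0'$ are the two ends of one of these crossings. That crossing cuts a bigon into two triangles. Exactly one of them is correctly oriented, and it is the only contribution. The product has bidegree $(-1,-1)$, so
$$\theta^-\cdot\theta^+=\Theta_0,$$
where $\Theta_0$ is obtained from $\Theta$ by using the lower point of $\delta_0\cap\delta_0'$.

Represent $\xi$ by an arc on $\Sigma$ joining two basepoints, which crosses $\delta_0'$ once and misses the other $\delta_i'$. Let $A'$ count disks with the factor $\xi\cdot\partial_{\delta'}\phi$. The arc meets the $\delta_0'$--edge of just one of the two thin bigons, so $A'\Theta=\Theta_0$. Let $f$ be the triangle map for $(\bs\alpha,\bs\delta,\bs\delta')$, modulo $(U,V)$. Counting the ends of one-dimensional moduli spaces of triangles, with the factor $\xi\cdot\partial_{\delta'}$, gives
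$$f(\,\cdot\otimes\Theta_0)=f(\,\cdot\otimes A'\Theta)\simeq A'\circ f(\,\cdot\otimes\Theta).$$
For a disk between $\bs\alpha$ and $\bs\delta'$ avoiding the basepoints, $\xi\cdot\partial_{\delta'}\phi=-\xi\cdot\partial_\alpha\phi$. So the last $A'$ is $A_\xi$, which proves the third relation.
\end{proof}

\subsection{The bottom term}

Put $\mathcal B=H(K,-g;\omega)$ and $\mathcal N=H(L,-g;\omega)$. By (F4), both links have no homology below these gradings. Write $\im\partial_z$ and $\ker\partial_w$ for the intersections of these subspaces of $H(K;\omega)$ with $\mathcal B$.

\begin{prop}\label{prop:Key}
There are linear maps $s\co\mathcal B\to\mathcal N$ and $m\co\mathcal N\to\mathcal B$ such that
$$\ker s\subset\im\partial_z,\qquad\ker\partial_w\subset\im m,\qquad s\circ m=A_\xi.$$
\end{prop}
\begin{proof}
By (F3), $\mathcal B$ is the lowest term $H(\widetilde K,-g-\frac12;\omega)$, and $\im\partial_z$ and $\ker\partial_w$ may be computed for $\widetilde K$. Work with the cancelled complexes, and expand each $R$--linear map as $f=f_0+Uf_w+Vf_z+UVf_{wz}$. Let $s=s_0^+$ and $m=m_0^-$. These map between $\mathcal B$ and $\mathcal N$, and $s\circ m=A_\xi$.

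Write $m^+s^++V=\partial J+J\partial$, with $J$ homogeneous. The coefficient of $V$ gives
$$\mathrm{id}=m_z^+s_0^++m_0^+s_z^++\partial_zJ_0+J_0\partial_z.$$
Let $y\in\mathcal B$. Then $\partial_zy=0$. Also $s_z^+y=0$, since it has grading $-g-1$. So $y=m_z^+s(y)+\partial_zJ_0y$, which proves the first inclusion.

Now write $m^-s^-+U=\partial J'+J'\partial$, with $J'$ of degree $-1$. The coefficient of $U$ gives
$$\mathrm{id}=m_w^-s_0^-+m_0^-s_w^-+\partial_wJ'_0+J'_0\partial_w.$$
For $y\in\mathcal B$, the gradings force $s_0^-y=0$ and $J_0'y=0$, while $s_w^-y\in\mathcal N$. So $y=m(s_w^-y)+J_0'\partial_wy$, which proves the second inclusion.
\end{proof}

Let $M$ and $M_a$ be the sutured complements of $F$ and $F_a$.

\begin{cor}\label{cor:Incl}
Let $c\subset F$ be a nonseparating simple closed curve. Then $\ker\partial_w\subset\im\partial_z$ in $H(K,-g;c)$.
\end{cor}
\begin{proof}
Choose $a$ meeting $c$ once. Then $c$ is the union of $\xi$ and an arc in $F_a$, so $c$ and $\xi$ have the same image in $H_1(M_a,\partial M_a)$. By Theorem~\ref{thm:Decomp} and Lemma~\ref{lem:Deriv}, $A_\xi=A_c=0$ on $\mathcal N=H(L,-g;c)$. Hence
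$$\ker\partial_w\subset\im m\subset\ker s\subset\im\partial_z.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sivek}]
Take $c$ as in Corollary~\ref{cor:Incl}, and consider
$$H(K,-g;c)\xrightarrow{\ \partial_w\ }H(K,1-g;c)\xrightarrow{\ \partial_z\ }H(K,-g;c).$$
As in \cite{NiNext}, the composition is zero, because it equals $\partial_w\partial_z$ and $\partial_z$ vanishes on the bottom term. For these two maps we therefore have
\begin{equation}\label{eq:Count}
\begin{split}
\rank H(K,1-g;c)&\ge\rank\partial_z+\rank\partial_w\\
&\ge\rank\ker\partial_w+\rank\partial_w=\rank H(K,-g;c).
\end{split}
\end{equation}
Both maps preserve the Spin$^c$ structure. In a torsion Spin$^c$ structure, $\partial_w$ raises the Maslov grading by one and $\partial_z$ lowers it by one. So (\ref{eq:Count}) holds for each Spin$^c$ structure, and for the Maslov gradings $d+1$ on the left and $d$ on the right.

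The curve $c$ is trivial in $H_1(M,\partial M)$. By Theorem~\ref{thm:Decomp}, $H(K,-g;c)$ has the same total rank as $\HFK(Y,K,-g)$. By (F2), the two ranks then agree in each Spin$^c$ structure and grading. Again by (F2), the left side of (\ref{eq:Count}) can only increase when we remove the twisting. The theorem now follows from (F5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Gap}]
The kernel of $H_1(F)\to H_1(Y;\Q)$ contains a primitive class, which is represented by a nonseparating simple closed curve $c$. By (F1), the inequality (\ref{eq:Count}) holds without twisting. By (F5), the rank of $\partial_w$ on the grading $-g$ equals the rank of $\partial_z$ on the grading $g$. Thus the ranks of $\partial_z$ on the distinct gradings $g$ and $1-g$ add up to at least $\rank\HFK(Y,K,g)$. Finally,
$$\rank\HF(Y)\le\rank\HFK(Y,K)-2\rank\partial_z.\qedhere$$
\end{proof}

\section{A homological action of maximal rank}

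Let $(\Sigma,\bs\alpha,\bs\beta)$ be an admissible diagram for a balanced sutured manifold $(M,\gamma)$. Coefficients are untwisted in this section. Let $b_\pm\subset R_\pm(\gamma)$ be embedded arcs, both running from a point $p$ to a different point $q$ on the sutures. We draw them on $\Sigma$, with $b_-$ disjoint from $\bs\alpha$ and $b_+$ disjoint from $\bs\beta$, and we push $p,q$ slightly into the interior.

Let $\alpha_0$ and $\beta_0$ be the boundaries of thin neighborhoods of $b_-$ and $b_+$. Let $\Sigma^*$ be $\Sigma$ with small holes at $p$ and $q$. The diagram
\begin{equation}\label{eq:Star}
(\Sigma^*,\bs\alpha\cup\{\alpha_0\},\bs\beta\cup\{\beta_0\})
\end{equation}
defines a sutured manifold $M^*$. It is the exterior of the knot obtained by pushing $b_+\cup b_-$ into $M$. Let $\xi$ be a short arc from the hole at $p$ to $\partial\Sigma$.

\begin{prop}\label{prop:Corner}
Suppose that $SFH(M)\ne0$, and that $c_1(\s)$ vanishes on $H_2(M)$ for every $\s$ in its support. Suppose that the rank of $A_\xi$ on $SFH(M^*)$ is at least $\rank SFH(M)$. Then there is a class $u\in H^1(M;\Q)$ with the following properties.
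\begin{itemize}
\item[\rm(1)] On $R_\pm(\gamma)$, the class $u$ is given by intersection with $b_\pm$.
\item[\rm(2)] $u(\s-\s')=0$ for all $\s,\s'$ in the support of $SFH(M)$.
\end{itemize}
\end{prop}

\begin{proof}
Near $p$, the curves $\alpha_0,\beta_0$ meet at the two vertices of a bigon containing $p$. Let $e_p$ be the vertex facing $\partial\Sigma$. Two opposite quadrants at $e_p$ lie in regions that meet $\partial\Sigma^*$, as for the contact generator of \cite{HKM}. Call the other two quadrants {\it open}. By an isotopy we can choose the order in which $b_+$ and $b_-$ leave $p$. We choose it so that, for any domain from $\mathbf v$ to $\mathbf v'$, the multiplicities in the open quadrants add up to
\begin{equation}\label{eq:Corner}
\#(\mathbf v'\cap\{e_p\})-\#(\mathbf v\cap\{e_p\}).
\end{equation}
Define $e_q$ in the same way.

Let $\mathcal P_0$ be the difference of the neighborhoods of $b_-$ and $b_+$. It is a periodic domain, with multiplicities $1$ and $-1$ in the open quadrants at $e_p$. By (\ref{eq:Corner}), any periodic domain is a multiple of $\mathcal P_0$ plus a periodic domain of $(\Sigma,\bs\alpha,\bs\beta)$. In particular, the diagram (\ref{eq:Star}) is admissible.

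\medskip\noindent{\bf Step 1.} {\it Two copies of $SFH(M)$ have the same image in $SFH(M^*)$.}

The generators containing $e_p$ have the form $e_p\mathbf x$, with $\mathbf x\in\mathbb T_\alpha\cap\mathbb T_\beta$. By (\ref{eq:Corner}), a nonnegative domain starting at such a generator ends at another one, and vanishes near $e_p$. Its boundary then has no part on $\alpha_0$ or $\beta_0$. So these generators span a subcomplex $C_p$, isomorphic to the complex of $M$. The same holds at $q$, and we get maps
$$\iota_p,\iota_q\co SFH(M)\to SFH(M^*).$$

Let $\xi$ pass close to $e_p$. Then $\xi\cdot\partial_\alpha\phi$ is, up to sign, the multiplicity of $\phi$ in one open quadrant. By (\ref{eq:Corner}), $A_\xi$ maps the whole complex into $C_p$. So $\im A_\xi\subset\im\iota_p$ on homology.

Let $\xi'$ be the corresponding arc at $q$. Each of $\xi,\xi'$ meets the $\alpha$--curves in just one point, which lies on $\alpha_0$. These points cut $\alpha_0$ into two arcs, and the projection onto the generators with a coordinate on one of the arcs is a homotopy from $A_\xi$ to $A_{\xi'}$. Hence $\im A_\xi\subset\im\iota_q$ as well. By the rank hypothesis, $\iota_p$ and $\iota_q$ are injective and have the same image.

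\medskip\noindent{\bf Step 2.} {\it The class $u$.}

The Spin$^c$ structures of $e_p\mathbf x$ and $e_q\mathbf x$ differ by a class $\epsilon_0\in H_1(M^*)$ which is independent of $\mathbf x$. The support of the common image is finite, nonempty, and invariant under translation by $\epsilon_0$. So $\epsilon_0$ is torsion. There is therefore a rational $2$--chain $D$, vanishing near $\partial\Sigma^*$, with $\partial D=\sigma_\alpha-\sigma_\beta$. Here $\sigma_\alpha$ is an arc of $\alpha_0$ from $e_p$ to $e_q$ plus a rational combination of closed $\alpha$--curves, and $\sigma_\beta$ is similar.

Fill in the holes, and prolong both arcs to $\partial\Sigma$ by the same two short segments. Then $\sigma_\alpha$ and $\sigma_\beta$ become homologous relative cycles in $\Sigma$. Intersection with this class vanishes on $\bs\alpha$ and on $\bs\beta$, so it defines $u\in H^1(M;\Q)$. Property (1) holds by construction.

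Let $\mathbf x,\mathbf y\in\mathbb T_\alpha\cap\mathbb T_\beta$. Their Spin$^c$ structures differ by the loop that goes from $\mathbf x$ to $\mathbf y$ along $\bs\alpha$ and returns along $\bs\beta$. Along the first half of this loop, the average multiplicity of $D$ changes only when we cross $\sigma_\beta$, and the second half does not cross $\sigma_\beta$. Thus
\begin{equation}\label{eq:nD}
n_{\mathbf x}(D)-n_{\mathbf y}(D)=\pm u(\s(\mathbf x)-\s(\mathbf y)).
\end{equation}

\noindent{\bf Step 3.} {\it Maslov gradings.}

Let $\mathcal O\subset\mathrm{Spin}^c(M^*)$ be a coset of the torsion subgroup of $H_1(M^*)$ which meets the support of the common image. Every periodic domain has Maslov index zero in $\mathcal O$. For domains from $(\Sigma,\bs\alpha,\bs\beta)$, this is the hypothesis on $c_1$. For $\mathcal P_0$, the Euler measure and the point measure at $e_p\mathbf x$ both vanish.

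The generators in $\mathcal O$ therefore have a relative $\Q$--grading
$$\gr(\mathbf v,\mathbf v')=\widehat\chi(E)+n_{\mathbf v}(E)+n_{\mathbf v'}(E),$$
where $E$ is any rational domain from $\mathbf v$ to $\mathbf v'$ and $\widehat\chi$ is the Euler measure; see \cite{LL}. In particular,
$$\gr(e_p\mathbf x,e_q\mathbf x)=\kappa+2n_{\mathbf x}(D),\qquad\text{where }\kappa=\widehat\chi(D)+n_{e_p}(D)+n_{e_q}(D).$$

Let $W\ne0$ be the summand of $SFH(M)$ coming from those $\mathbf x$ for which $e_p\mathbf x$, or equivalently $e_q\mathbf x$, lies in $\mathcal O$. The Spin$^c$ structures of these $\mathbf x$ differ by torsion classes of $H_1(M)$. By (\ref{eq:nD}), $n_{\mathbf x}(D)$ is the same for all of them. So $\iota_q^{-1}\iota_p$ is an automorphism of the finite-dimensional graded space $W$, homogeneous of degree $\pm(\kappa+2n_{\mathbf x}(D))$. This degree must be zero.

Thus $n_{\mathbf x}(D)=-\kappa/2$ whenever $\s(\mathbf x)$ is in the support of $SFH(M)$. Since $\kappa$ does not depend on $\mathcal O$, property (2) follows from (\ref{eq:nD}).
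\end{proof}

\section{A fibering criterion}

The proof of the next lemma is modeled on the double curve sum arguments of Ghiggini \cite{Gh}, Ni \cite{NiFibred} and Juh\'asz \cite{Ju2}. Planarity allows us to do without their assumptions on the second homology.

\begin{lem}\label{lem:Fiber}
Let $X$ be a compact, connected, oriented, irreducible $3$--manifold bounded by incompressible tori $T_0,\dots,T_k$, with $k\ge1$. Let $\rho\in H^1(X)$ be dual to a connected planar surface which meets each $T_j$ in one essential curve $\lambda_j$, oriented as its boundary. Suppose that $u\in H^1(X)$ and $n\ge1$ satisfy $u(\lambda_j)>0$ for $1\le j\le k$, and
$$x(n\rho+u)+x(n\rho-u)=2n\,x(\rho).$$
Then $\rho$ is the class of a fibration of $X$ over $S^1$.
\end{lem}

\begin{proof}
Since $\sum\lambda_j=0$ in $H_1(X)$, the class $u$ is nonzero on the sum of any nonempty proper subset of the $\lambda_j$. This has two consequences for a properly embedded oriented surface bounded by one copy of each $\lambda_j$. First, its whole boundary lies on one component. Second, if that component is planar, then $u$ is nonzero on every simple closed curve in it which does not bound a disk there.

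Choose incompressible norm minimizing surfaces $S_\pm$ dual to $n\rho\pm u$, without spheres or disks, which meet each $T_j$ in coherently oriented essential curves. Their slopes on $T_j$ are different, because $u(\lambda_j)\ne0$. Isotope them so that their boundaries meet minimally, and so that no closed curve of $S_+\cap S_-$ bounds a disk in either surface.

Let $S$ be their oriented sum. It is dual to $2n\rho$, and meets $T_j$ in $2n$ coherent copies of $\lambda_j$. It has no sphere or disk components, so
$$-\chi(S)=2n\,x(\rho)\le2n(k-1).$$
By \cite{Th}, $S$ is a disjoint union of $2n$ surfaces dual to $\rho$. Each of them has a component with $k+1$ boundary curves. Comparing Euler characteristics, these components $P_1,\dots,P_{2n}$ are planar, and all other components are tori.

Each component of $S_+\cap S_-$ leaves a {\it seam}. This is an annulus or a rectangle which joins the positive side of one sheet of $S$ to the negative side of another. Cutting $X$ along $S$ and the seams gives the components of $X\setminus(S_+\cup S_-)$, and $u$ vanishes on each of these.

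The core of an annular seam is homotopically nontrivial in $X$, and $u$ vanishes on it. So no annular seam meets any $P_l$. The rectangular seams cut each side of $P_l$ into pieces on which $u$ vanishes. Every simple closed curve in such a piece bounds a disk in $P_l$. Since the cuts are made along proper arcs, all the pieces are disks.

Let $D$ be a piece on the positive side of $P_l$, and let $C$ be the adjacent component of $X$ cut along $S$ and the seams. Along $\partial D$ are attached, alternately, seams and rectangles in $\partial X$. They form an annulus in $\partial C$. The other end of this annulus bounds a piece $D'$ on the negative side of some $P_{l'}$. We have found a sphere in $\partial C$, and it bounds a ball in $X$. The ball lies on the side of $C$, since the other side contains part of $\partial X$. It contains no component of the incompressible surfaces $S_\pm$. Hence $C\cong D\times I$.

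Gluing these balls along the seams, we see that the region on the positive side of $P_l$ is $P_l\times I$, with some $P_{l'}$ at its other end. The union of these $2n$ products is open and closed in $X$. So $X$ fibers, with the $P_l$ as fibers.
\end{proof}

\section{Floer simple knots}

The K\"unneth formula \cite{OSzKnot} gives the ``if'' part of Theorem~\ref{thm:Main}. Since $\HF$ of a closed manifold is never zero (see \cite{HN}), it also allows us to discard summands of the knot exterior. If $K$ bounds a disk there is nothing more to prove.

We therefore assume in this section that $K\subset Y$ is null-homologous and Floer simple, and that its exterior $X$ is irreducible with incompressible boundary. Let $F$ have the least genus $g\ge1$ among all Seifert surfaces for $K$, in all homology classes. Then $F$ is norm minimizing, so its sutured complement $M$ has
$$SFH(M)\cong\HFK(Y,K,[F],-g)\ne0.$$
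Our goal is to show that $K$ is fibered.

\subsection{Tori in the knot exterior}

We regard $H^1(Y)$ as the subgroup of $H^1(X)$ vanishing on the meridian. It consists of the classes dual to closed surfaces.

\begin{lem}\label{lem:Torsion}
$\HFK(Y,K)$ is supported in torsion Spin$^c$ structures on $Y$, and $H^1(Y;\Q)$ is spanned by the duals of incompressible tori in $X$.
\end{lem}
\begin{proof}
The groups $\HFK(Y,K)$ and $\HF(Y)$ have the same rank in each Spin$^c$ structure. If the Thurston norm of $Y$ vanishes, the first statement follows from the adjunction inequality \cite{OSzAnn2}.

In general we use Chen's theorem \cite[Theorem~1.1]{Chen}: {\it a rationally null-homologous Floer simple knot in a closed irreducible $3$--manifold with nonzero Thurston norm is the unknot.} Suppose that the first statement fails. By (F5) and (\ref{eq:Width}), some $\psi\in H^1(Y)$ has $x(\psi)>0$ in $X$. Let $Y'$ be the result of $n$--surgery on $K$, and let $K'$ be the core of the surgery. For large $n$, the manifold $Y'$ is irreducible \cite{GL}.

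We claim that $K'$ is Floer simple for large $n$. By the large surgery formula \cite{OSzKnot}, each Spin$^c$ summand of $\widehat{CF}(Y')$ is equivalent to a subquotient $C\{\max(i,j-l)=0\}$ of the knot complex of $K$. By \cite[Section~4]{HP}, the filtration induced by $K'$ is the two-step filtration given by the subcomplex $C\{i<0,j=l\}$. Since $K$ is Floer simple, its reduced complex has no vertical or horizontal arrows. So the differential on this subquotient is zero, which proves the claim.

Apply (\ref{eq:Width}) to $\psi$, with sutures along the meridian of $K'$. It shows that $\HFK(Y',K')$ is nonzero in some non-torsion Spin$^c$ structure on $Y'$. The same is then true of $\HF(Y')$, so $Y'$ has nonzero Thurston norm. But $K'$ has order $n$ in $H_1(Y')$, contradicting Chen's theorem.

This proves the first statement. By (\ref{eq:Width}), $x$ vanishes on $H^1(Y)$. As $X$ is irreducible, each class in $H^1(Y)$ is dual to a union of incompressible tori.
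\end{proof}

\begin{lem}\label{lem:Rank}
The map $H_1(F;\Q)\to H_1(Y;\Q)$ is injective. For each nonseparating arc $a\subset F$, the rank of $A_\xi$ on $SFH(M_a)$ equals $\rank SFH(M)$.
\end{lem}
\begin{proof}
The first statement follows from Theorem~\ref{thm:Gap}. For the second, apply Proposition~\ref{prop:Key} with $\omega=0$. Since $\partial_z=\partial_w=0$, the map $s$ is injective and $m$ is surjective. So $A_\xi=s\circ m$ has the same rank as $\mathcal B$. Now apply Theorem~\ref{thm:Decomp}.
\end{proof}

\begin{lem}\label{lem:Pieces}
There are disjoint once-punctured tori $G_1,\dots,G_g\subset\mathrm{int}\,F$, and disjoint submanifolds $G_i\times S^1\subset X$ with incompressible boundary, which meet $F$ exactly in $G_i=G_i\times\{1\}$.
\end{lem}
\begin{proof}
Let $\mathcal T$ be the union of the JSJ tori of $X$. Isotope $F$ to meet $\mathcal T$ minimally, so that it is horizontal or vertical in each Seifert piece \cite{Hat}. An incompressible torus in $X$ is isotopic into a Seifert piece, or is parallel to a component of $\mathcal T\cup\partial X$.

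By Lemmas~\ref{lem:Torsion} and \ref{lem:Rank}, the duals of such tori span $H^1(F;\Q)$. Hence $H_1(F;\Q)$ is spanned by the curves of $F\cap\mathcal T$, together with curves lying in Seifert pieces. The curves of $F\cap\mathcal T$ have zero intersection number with all of these. So they are null-homologous in $F$, and each of them separates $F$. Since the intersection form of $F$ has rank $2g$, the genera of the components of $F\setminus\mathcal T$ in Seifert pieces add up to $g$.

Let $E$ be such a component, of positive genus, lying in a Seifert piece $X'$. It suffices to show that $X'\cong E\times S^1$ and $F\cap X'=E$. Let $\widehat E$ be $E$ with its boundary capped off. By the last paragraph and Lemma~\ref{lem:Rank}, $H_1(\widehat E;\Q)$ injects into $H_1(X;\Q)$.

The surface $E$ is horizontal, so it cuts $X'$ into $I$--bundles. If these were twisted, an orientation-reversing involution of $\widehat E$ would act trivially on $H_1(\widehat E;\Q)$, which is impossible. So $E$ is a fiber of $X'$, and its monodromy $\theta$ is periodic and acts trivially on $H_1(\widehat E;\Q)$. Another component of $F\cap X'$ would be parallel to $E$, contradicting Lemma~\ref{lem:Rank}. So $F\cap X'=E$.

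Suppose that $\theta\ne\mathrm{id}$. By the Lefschetz formula, $\widehat E$ is a torus and $\theta$ has no fixed point on it. Then each boundary torus of $X'$ contains at least two curves of $\partial E$, so $\partial F$ is not a curve of $\partial E$. Let $F'$ be the component of $\overline{F\setminus E}$ containing $\partial F$, and let $\delta'=F'\cap E$. Let $\delta''$ be a curve of $\partial E$ next to $\delta'$ on the same torus. It bounds another component $F''$ of $\overline{F\setminus E}$. The union of $F'$, $F''$ and the annulus between $\delta'$ and $\delta''$ is a Seifert surface of genus less than $g$. This contradicts the choice of $F$, so $\theta=\mathrm{id}$.
\end{proof}

\subsection{The planar part of the Seifert surface}

Remove the interiors of the $G_i\times S^1$ from $X$ to get a manifold $X_0$. It is irreducible and has incompressible boundary. The surface $P=F\cap X_0$ is connected and planar. Give $X_0$ two meridional sutures on $\partial X$, and two sutures parallel to $S^1$ on each $\partial G_i\times S^1$. Then $X_0$ is the exterior of a link with Seifert surface $P$. Let $M_0$ be the sutured complement of $P$. Thus $M$ is the union of $M_0$ and the products $G_i\times I$.

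Choose nonseparating simple closed curves $c_i\subset G_i$, and decompose $M$ along the product annuli $c_i\times I$. The resulting manifold $M_1$ is $M_0$ with the product of a pair of pants and $I$ glued to each suture $\partial G_i$. A diagram for $M_1$ is obtained from a diagram $(\Sigma,\bs\alpha,\bs\beta)$ for $M_0$ by making a hole next to each boundary circle $\partial G_i$. Holes in regions that already meet the boundary do not affect the chain complex or the Maslov indices. Theorem~\ref{thm:Decomp} and Lemma~\ref{lem:Torsion} now show that
\begin{equation}\label{eq:M0}
SFH(M_0)\cong SFH(M),
\end{equation}
and that $c_1(\s)$ vanishes on $H_2(M_0)$ for each $\s$ in the support of $SFH(M_0)$.

\begin{lem}\label{lem:u}
There is a class $u\in H^1(X_0)$ which is positive on each boundary curve $\partial G_i$ of $P$, and whose restriction to $M_0$ is constant on the support of $SFH(M_0)$.
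\end{lem}
\begin{proof}
Fix $i$, and choose an arc $b\subset P$ from $\partial F$ to $\partial G_i$. Let $b_\pm$ be its copies in $R_\pm(M_0)$. Prolong $b$ inside $G_i$ until it reaches $c_i$. Let $a\subset F$ be the arc that follows $b$, goes once around parallel to $c_i$, and returns along $b$. It is nonseparating, and is disjoint from all the $c_j$.

The manifold $M_a$ is obtained from $M$ by attaching a $2$--handle along the union of the copies $a_\pm\subset R_\pm(M)$ of $a$. In a Heegaard diagram, this attaches a band to the surface at the ends of $a$, and closes up $a_-$ and $a_+$ through the band to give a new $\alpha$--curve and a new $\beta$--curve. The arc $\xi$ is the cocore of the band.

The product annuli $c_j\times I$ lie in $M_a$, and we can decompose along them one at a time using Theorem~\ref{thm:Decomp}(b). The result is $M_1$ with the same $2$--handle attached. In the diagram for $M_1$, the arc $a_\pm$ runs along $b_\pm$, around the hole next to $\partial G_i$, and back. Call this hole $q$. The two ends of $a$ are adjacent, so the band creates another hole $p$. Ignoring the holes next to $\partial G_j$ for $j\ne i$, we get exactly the diagram (\ref{eq:Star}) for $M_0$ and $b_\pm$, with the same arc $\xi$.

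By Lemma~\ref{lem:Rank} and (\ref{eq:M0}), the rank of $A_\xi$ in this diagram is $\rank SFH(M_0)$. So Proposition~\ref{prop:Corner} gives $u_i\in H^1(M_0;\Q)$, constant on the support. Its restrictions to $R_+$ and $R_-$ agree under the gluing that produces $X_0$, so it extends to $X_0$. After a change of sign if needed, it takes the value $1$ on $\partial G_i$, and $0$ on $\partial G_j$ for $j\ne i$. Let $u$ be a positive integral multiple of $\sum u_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $\rho\in H^1(X_0)$ be dual to $P$. Take the center of symmetry of the support of $SFH(X_0)$ as the origin. Then the left side of (\ref{eq:Width}) is $-2$ times the minimum of $\psi$ on the support.

By Theorem~\ref{thm:Decomp}, the part of the support on which $\rho$ is minimal is the image of the support of $SFH(M_0)$. The class $u$ of Lemma~\ref{lem:u} is constant on this part. For large $n$, the minima of $n\rho+u$ and $n\rho-u$ are attained there, so they add up to $2n$ times the minimum of $\rho$. Since $|\rho(h_j)|=1$, we also have
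$$|(n\rho+u)(h_j)|+|(n\rho-u)(h_j)|=2n\,|\rho(h_j)|$$
for large $n$. Hence (\ref{eq:Width}) gives
$$x(n\rho+u)+x(n\rho-u)=2n\,x(\rho).$$
By Lemma~\ref{lem:Fiber}, $\rho$ is the class of a fibration of $X_0$. This fibration extends over the pieces $G_i\times S^1$, so $K$ is a fibered knot.

Baldwin and Vela-Vick \cite[Section~2]{BVV} showed that a fibered knot is not Floer simple unless its monodromy is the identity. Therefore $(Y,K)=(Y_{2g},B_g)$.
\end{proof}

\section{Floer simple links}

\begin{proof}[Proof of Corollary~\ref{cor:Link}]
By the K\"unneth formula, a split sum of null-homologous links is Floer simple if and only if each summand is. If $L$ is the binding of an open book with identity monodromy, then so is $\kappa(L)$. Hence $\kappa(L)$ is a Borromean knot, which proves the ``if'' part.

For the converse, decompose the exterior of $L$ into primes. Each resulting sublink is null-homologous. So we may assume that the exterior is irreducible, and by Theorem~\ref{thm:Main} that $L$ has $n\ge2$ components. The boundary of the exterior is then incompressible.

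The exterior of $\kappa(L)$ is obtained from that of $L$ by gluing together $n-1$ pairs of meridional annuli, so it is irreducible too. By Theorem~\ref{thm:Main}, it is a product $F\times S^1$ whose circle fiber is the meridian. The $n-1$ annuli are incompressible, nonseparating, and bounded by fibers, so they can be made vertical. Cutting along them shows that the exterior of $L$ is a product $S\times S^1$, with the meridians as fibers. Thus $L$ is the binding of the open book with page $S$ and identity monodromy. Finally, $[L]=0$ in $H_1(Y)\cong H_1(S)$, so $L$ is oriented as the boundary of $S$ for one of the two orientations of $S$.
\end{proof}

\end{document}
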